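\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\fun}{\mathrm{fun}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\cen}{\mathrm{cen}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ri}{\mathbf{i}}
\newcommand{\rj}{\mathbf{j}}
\newcommand{\rx}{\mathbf{x}}
\newcommand{\ry}{\mathbf{y}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}

\begin{document}
\title{Functionality and Stability Characterize\\ the Bipartite Graphs Defined by Equalities}
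\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\emph{Functionality} is a common generalization of degeneracy, twin-width and symmetric difference. It was introduced as a tool for finding short adjacency labels.
We determine the structure that it imposes on bipartite graphs that are \emph{stable}, i.e., contain no large half graph.
A class of bipartite graphs is stable and has bounded functionality if and only if its adjacency is a Boolean function of boundedly many equality tests between vertex labels.
Hence all such classes have $O(\log n)$-bit adjacency labels and constant-size adjacency sketches.
The theorem also describes by forbidden submatrices the communication problems of constant cost with an Equality oracle, and the Boolean matrices of bounded factorization norm.
The only obstructions are half graphs, two-sided cover-free families, and complements of the latter.
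\end{abstract}

\section{Introduction}

A vertex $v$ of a graph is a \emph{function} of a set $U$ of other vertices if, for the vertices $w\notin U\cup\{v\}$, the set $N(w)\cap U$ determines whether $w$ is adjacent to $v$.
The \emph{functionality} $\fun(G)$ is the least $k$ such that every nonempty induced subgraph of $G$ has a vertex that is a function of at most $k$ vertices~\cite{ACLZ,AAL}.
The \emph{symmetric difference} $\sd(G)$ is defined in the same way, asking instead for two vertices that at most $k$ other vertices tell apart. It satisfies $\fun(G)\le \sd(G)+1$.

Both parameters come from the study of \emph{implicit representations}, which are vertex labels of $O(\log n)$ bits such that two labels determine adjacency.
A class of bounded functionality has only $2^{O(n\log n)}$ graphs on $n$ vertices~\cite{ACLZ}, as is necessary for such labels.
This count alone is not sufficient, by a theorem of Hatami and Hatami~\cite{HH}.
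The question of implicit representations was raised again by Bonnet et al.~\cite{BDSZ} for the special case of bounded symmetric difference.

The size of functionality is by now well studied.
Dvořák et al.~\cite{DFOPSV} placed its maximum on $n$ vertices between $\Omega(\sqrt n)$ and $O(\sqrt{n\ln n})$ and estimated it for random graphs.
Sylvester et al.~\cite{SZZ} found its order for $G(n,p)$ for every $p$.
Much less is known about what a graph of bounded functionality looks like.
The definition offers only an elimination order, in which recovering one adjacency may lead through arbitrarily many other vertices.

A second line of work starts from randomized communication.
Harms, Wild and Zamaraev~\cite{HWZ} study \emph{adjacency sketches}, random labels that determine each adjacency with probability at least $2/3$.
They show that a hereditary class with sketches of constant size must be stable.
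They also conjectured the converse for classes with $2^{O(n\log n)}$ graphs, which turned out to be false~\cite{HHHa}.
It does hold for interval graphs, permutation graphs and bounded twin-width~\cite{HWZ}, and for unit disk graphs~\cite{HZ}.
In each of these cases, a separate argument shows that adjacency reduces to boundedly many equality tests.
Classes with this property are called \emph{set-defined}; see Adenwalla et al.~\cite{ABHSZ} for further examples.
Their bipartite versions are the communication problems that have deterministic protocols of constant cost with an Equality oracle~\cite{HHHb}.
Beke et al.~\cite{BGHJN} recently proved that these are exactly the problems of bounded factorization norm.

\subsection{Our Results}

We show that the two lines of work describe the same bipartite graphs.
A bipartite graph $G$ comes with fixed sides $X$ and $Y$, whose elements we call \emph{rows} and \emph{columns}.
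We write $x\sim y$ for adjacency, $G[A,B]$ for the subgraph induced by $A\subseteq X$ and $B\subseteq Y$, and $\overline G$ for the bipartite complement.
We need four more notions.
\begin{itemize}
\item A \emph{ladder} (or half graph) of size $h$ consists of rows $x_1,\dots,x_h$ and columns $y_1,\dots,y_h$ with $x_i\sim y_j$ if and only if $i\le j$. A class is \emph{stable} if the ladders in its graphs have bounded size.
\item The \emph{equality dimension} $\eq(G)$ is the least $m$ for which there are maps $f_1,\dots,f_m$ on $X$, maps $g_1,\dots,g_m$ on $Y$, and a function $\Phi\colon 2^{[m]}\to\{0,1\}$ such that
\[
x\sim y \iff \Phi\bigl(\{s\in[m] : f_s(x)=g_s(y)\}\bigr)=1 .
\]
\item A vertex is \emph{$k$-covered} if all but at most $k$ of its neighbors lie in the union of the neighborhoods of at most $k$ other vertices. Let $\cov(G)$ be the least $k\ge1$ such that every nonempty induced subgraph of $G$ has a $k$-covered vertex.
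\item The \emph{factorization norm} $\gamma_2(G)$ is the least value of $\max_x\|u_x\|\cdot\max_y\|v_y\|$ over real vectors such that $\ip{u_x}{v_y}$ is $1$ on edges and $0$ on non-edges.
\end{itemize}

\begin{theorem}\label{thm:main}
For a class $\mathcal G$ of bipartite graphs, the following are equivalent.
\begin{enumerate}
\item[(a)] $\mathcal G$ is stable and has bounded functionality.
\item[(b)] $\mathcal G$ is stable, and $\cov(G)$ and $\cov(\overline G)$ are bounded for $G\in\mathcal G$.
\item[(c)] $\mathcal G$ has bounded equality dimension.
\item[(d)] $\mathcal G$ has bounded factorization norm.
\end{enumerate}
\end{theorem}

Our contribution is that (a) and (b) imply (c).
The implication (c)$\Rightarrow$(a) is a short sunflower argument in the spirit of~\cite{AAL}, included for completeness.
The implication (d)$\Rightarrow$(c) is the theorem of Beke et al., and nothing else in this paper depends on it.
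Neither half of (a) can be dropped: ladders have bounded functionality, while incidence graphs of projective planes are stable and have functionality $\Theta(\sqrt n)$~\cite{DFOPSV}.

Condition (b) lists the obstructions.
A Boolean matrix of sufficiently large factorization norm contains a large ladder, or else it or its complement has a nonempty submatrix in which no row and no column is $k$-covered.
For labeling, the theorem has the following consequence.

\begin{corollary}\label{cor:labels}
Every stable class of bipartite graphs of bounded functionality, in particular of bounded symmetric difference, has an implicit representation and adjacency sketches of constant size.
Thus a hereditary class of bipartite graphs of bounded functionality has sketches of constant size if and only if it is stable.
\end{corollary}

For an arbitrary graph $G$, its \emph{double} is the bipartite graph on two copies of $V(G)$ whose biadjacency matrix is the adjacency matrix of $G$.
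A class of graphs is stable if its doubles are stable, and set-defined if its doubles have bounded equality dimension.

\begin{corollary}\label{cor:general}
A class of graphs is set-defined if and only if it is stable and its doubles have bounded functionality.
Every stable class of bounded functionality and bounded chromatic number is set-defined.
\end{corollary}

Doubles of graphs of bounded twin-width have bounded twin-width, so this recovers the result of~\cite{HWZ} for that parameter.
Our results have two limits.
The proof is by contradiction along a sequence of graphs and gives no explicit bound on $\eq(G)$.
Also, we do not know whether functionality of the graphs themselves can replace functionality of the doubles in the first part of Corollary~\ref{cor:general}.

\paragraph*{Technique}
By induction on the Littlestone dimension, we may assume that the graph is already understood inside the neighborhood of every vertex.
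We then measure, by a number $\kappa$, how cheaply the edges can be covered by bicliques in a fractional sense.
This is a vector analogue of the fractional blocky cover used by Göös, Harms and Riazanov~\cite{GHR}.
If $\kappa$ is bounded, stability lets us round the fractional cover to an exact one.

If $\kappa$ is large, duality gives a distribution on edges that is as hard to cover as the whole graph.
Call a vertex a \emph{helper} of $y$ if it is adjacent to most of the weighted neighborhood of $y$.
The main observation is that, for such an extremal distribution, the helper relation has a \emph{bounded} fractional cover, so it is defined by equalities.
We can therefore either delete all helpers while keeping a constant share of the weight, or merge large groups of vertices that help one another.
Merging raises a rank that stability bounds.
So we end with an induced subgraph without helpers, and it contradicts the bound on $\cov$.

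The sharp distributions that we merge are a form of the good sets of Malliaris and Shelah~\cite{MS}.
The rank is a finite version of the Cantor--Bendixson rank, and Step~4 of Lemma~\ref{lem:private} is a weighted variant of Füredi's method~\cite{Fur}.

\section{Equality Dimension}

\subsection{Basic Tools}

Let $Z$ be a set of vertices on one side of $G$.
Its \emph{Littlestone dimension} $L(Z)$ is defined as follows.
We put $L(\emptyset)=-1$ and $L(Z)\ge0$ otherwise.
For $\rho\ge 0$, we have $L(Z)\ge\rho+1$ if some vertex $u$ on the other side satisfies $L(Z\cap N(u))\ge\rho$ and $L(Z\setminus N(u))\ge\rho$.
Write $L(G)=\max\{L(X),L(Y)\}$.
These numbers do not increase when vertices are deleted, and do not change under complementation.
We use two classical facts.

\begin{theorem}[Shelah; see Hodges~\cite{Hod}]\label{thm:hodges}
For every $h$ there is $d$ such that $L(G)\le d$ whenever $G$ has no ladder of size $h$.
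\end{theorem}

Since the VC-dimension is at most the Littlestone dimension, uniform convergence takes the following form.

\begin{theorem}[Vapnik and Chervonenkis~\cite{VC}]\label{thm:vc}
For every $d$ there is a function $\delta_d(t)$, tending to $0$ as $t\to\infty$, with the following property.
If $L(G)\le d$ and $x_1,\dots,x_t$ are independent samples from a distribution $\mu$ on $X$, then
\[
\E\max_{y\in Y}\Bigl|\tfrac1t\,|\{l : x_l\sim y\}|-\mu(N(y))\Bigr|\le\delta_d(t).
\]
In particular, some $t$-tuple from the support of $\mu$ has error at most $\delta_d(t)$.
\end{theorem}

The equality dimension does not increase when we delete vertices, duplicate vertices or complement the graph.
A Boolean combination of $t$ graphs on the same sides, each of equality dimension at most $m$, has equality dimension at most $tm$.
We can also glue representations together.

\begin{lemma}\label{lem:glue}
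Suppose that the edges of $G$ are covered by rectangles $A\times B$ with $\eq(G[A,B])\le m$, and that each vertex belongs to at most $\lambda$ of these rectangles.
Then $\eq(G)$ is bounded in terms of $m$ and $\lambda$.
\end{lemma}
\begin{proof}
Fix a representation with $m$ tests for every rectangle, and let each vertex number its rectangles from $1$ to at most $\lambda$.
For $\alpha,\beta\in[\lambda]$ and $\Phi\colon2^{[m]}\to\{0,1\}$, consider the edges $xy$ such that rectangle $\alpha$ of $x$ is rectangle $\beta$ of $y$ and its representation uses $\Phi$.
These edges form a graph of equality dimension at most $m+1$.
One test compares the names of the rectangles, with unmatched dummy values at vertices whose rectangle is absent or does not use $\Phi$.
The other tests compare the labels inside the rectangles.
The graph $G$ is the union of these $\lambda^22^{2^m}$ graphs.
\end{proof}

\subsection{Vector Systems}

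A \emph{system} for $G$ assigns to each row $x$ a vector $a_x$ and to each column $y$ a vector $b_y$.
All the vectors lie in the same finite-dimensional Euclidean space, have nonnegative coordinates, and have norm at most $1$.
For a coordinate $e$, put $A_e=\{x: a_x(e)>0\}$ and $B_e=\{y: b_y(e)>0\}$.
The system has \emph{margin} $c$ if $\ip{a_x}{b_y}\ge c$ for every edge $xy$.
It is \emph{exact} if $\ip{a_x}{b_y}=0$ for every non-edge, that is, if each $A_e\times B_e$ is a biclique.
In an exact system we always delete the coordinates for which $A_e$ or $B_e$ is empty.
Then each $A_e$ and each $B_e$ lies in the neighborhood of a vertex.

\begin{lemma}\label{lem:convert}
If $\eq(G)\le m$, then $G$ has an exact system of margin $8^{-m}$.
More generally, if a system $(a,b)$ satisfies $\eq(G[A_e,B_e])\le m$ for every $e$, then there is an exact system $(a',b')$ with $\ip{a'_x}{b'_y}\ge8^{-m}\ip{a_x}{b_y}$ for every edge $xy$.
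\end{lemma}
\begin{proof}
Let $D$ be the set of labels in a representation of $G$.
Take a coordinate $(S,z,\chi)$ for every $S\in\Phi^{-1}(1)$, every $z\in D^S$, and every map $\chi\colon([m]\setminus S)\times D\to\{0,1\}$.
Let $n_S$ be the number of such maps.
Give $a_x$ the value $(2^mn_S)^{-1/2}$ at this coordinate if $f_s(x)=z_s$ for $s\in S$ and $\chi(s,f_s(x))=0$ for $s\notin S$, and the value $0$ otherwise.
Define $b_y$ in the same way, using $g_s$ and requiring $\chi(s,g_s(y))=1$.
The norms are at most $1$.
If $a_x$ and $b_y$ are both positive at $(S,z,\chi)$, then the labels of $x$ and $y$ agree exactly on $S$, so $x\sim y$.
Conversely, if they agree exactly on $S\in\Phi^{-1}(1)$, then at least a $4^{-m}$ fraction of the maps $\chi$ contribute to the inner product.
This proves the first claim.

For the second, let $(a^e,b^e)$ be an exact system of margin $8^{-m}$ for $G[A_e,B_e]$, extended by zero vectors.
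Put $a'_x=\bigoplus_e a_x(e)a^e_x$ and $b'_y=\bigoplus_e b_y(e)b^e_y$.
\end{proof}

\subsection{Rounding}

The next lemma turns an exact system into a representation by equalities.

\begin{lemma}\label{lem:round}
Suppose that $L(G)\le d$, that $G$ has an exact system of margin $c>0$, and that $\eq(G[X,N(x)])\le m$ for every row $x$.
Then $\eq(G)$ is bounded in terms of $d$, $c$ and $m$.
\end{lemma}
\begin{proof}
We prove the following for $\rho=d,d-1,\dots,-1$, with bounds $K$ and $\lambda$ that depend only on $\rho$, $d$ and $c$.
\begin{quote}
There is a family $\cL$ of subsets of $Y$, each contained in the neighborhood of a row, such that every column lies in at most $\lambda$ members of $\cL$.
Every $N(x)$ is covered by at most $K$ members of $\cL$ and at most $K$ sets $Z\subseteq N(x)$ with $L(Z)\le\rho$, called the \emph{remainders} of $x$.
\end{quote}
For $\rho=d$, take $\cL=\emptyset$ and the single remainder $N(x)$.
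For $\rho=-1$ the remainders are empty.
The lemma then follows from Lemma~\ref{lem:glue}, applied to the rectangles $\{x: x\text{ uses }B\}\times B$ with $B\in\cL$.

Assume the statement for some $\rho\ge0$, and call a set of columns \emph{low} if its Littlestone dimension is less than $\rho$.
For a remainder $Z$, let
\[
q(Z)=\{u\in X : Z\cap N(u)\text{ is not low}\}.
\]
If $u\notin q(Z)$, then $Z\cap N(u)$ is low.
If $u\in q(Z)$, then $Z\setminus N(u)$ is low, because $L(Z)\le\rho$.
Call $Z$ \emph{reducible} if it is covered by at most $K$ members of $\cL$ and at most $2K+1$ low sets.
Reducible remainders can be replaced by such covers.
Let $\mathcal Q$ be the family of all sets $q(Z)$ with $Z$ irreducible.
An irreducible remainder of $x$ is not low, so $x\in q(Z)$; in particular the members of $\mathcal Q$ are nonempty.

We claim that each row $u$ lies in at most $K$ members of $\mathcal Q$.
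It suffices to show that if $Z$ is irreducible and $u\in q(Z)$, then $q(Z)=q(Z')$ for some remainder $Z'$ of $u$.
Suppose not.
For each remainder $Z'$ of $u$, pick a row $u'$ in exactly one of $q(Z)$ and $q(Z')$.
Then both $Z\cap Z'\cap N(u')$ and $(Z\cap Z')\setminus N(u')$ are low.
Hence $Z$ is covered by these at most $2K$ sets, the low set $Z\setminus N(u)$, and the members of $\cL$ used by $u$.
This contradicts irreducibility.

For $q\in\mathcal Q$, fix $x_q\in q$, let $E_q$ be the set of coordinates $e$ with $A_e\subseteq q$, and add to $\cL$ the set
\[
Y_q=\Bigl\{y\in N(x_q) : \sum_{e\in E_q}b_y(e)^2\ge c^2/4\Bigr\}.
\]
Each $A_e$ is nonempty, so by the claim each coordinate lies in at most $K$ of the sets $E_q$.
Therefore each column lies in at most $4K/c^2$ of the new sets.

It remains to cover $Z\setminus Y_q$ by boundedly many low sets, where $Z$ is an irreducible remainder of $x$ and $q=q(Z)$.
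The set $Z\setminus N(x_q)$ is low.
Consider any other column $y\in Z\setminus Y_q$.
By the Cauchy--Schwarz inequality, the coordinates in $E_q$ contribute less than $c/2$ to $\ip{a_x}{b_y}\ge c$.
So the other coordinates contribute more than $c/2$, and the same inequality gives
\[
\sum_{e\notin E_q,\ y\in B_e}a_x(e)^2\ge c^2/4 .
\]
For each $e\notin E_q$, choose $u_e\in A_e\setminus q$ and put mass $a_x(e)^2$ on it.
This defines a measure on $X\setminus q$ of total mass at most $1$.
By exactness, it gives mass at least $c^2/4$ to $N(y)$ for every column $y$ under consideration.
Theorem~\ref{thm:vc}, applied to the normalized measure, gives boundedly many rows $u\notin q$ such that each of these columns is adjacent to one of them.
The corresponding sets $Z\cap N(u)$ are low, which completes the step.
\end{proof}

\section{Functionality}

In this section we prove Theorem~\ref{thm:main} and its corollaries.

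\subsection{The Short Implications}

\begin{proof}[Proof of (a)$\Rightarrow$(b)]
Let $\fun(G)\le k$ and let $H$ be a nonempty induced subgraph of $G$ or of $\overline G$.
By symmetry, we may assume that there are a column $y$, a set $U$ of at most $k$ other columns, and a set $R$ of at most $k$ rows of $H$ such that, for rows $x\notin R$, the set $N_H(x)\cap U$ determines whether $x$ is adjacent to $y$.
If no row outside $R$ with $N_H(x)\cap U=\emptyset$ is adjacent to $y$, then $y$ is $k$-covered.
Otherwise every row outside $R$ has a neighbor in $U\cup\{y\}$, so any column outside $U\cup\{y\}$ is $(k+1)$-covered.
If there is no such column, then every row has degree at most $k+1$ and is $(k+1)$-covered.
Thus $\cov(G),\cov(\overline G)\le k+1$.
\end{proof}

A \emph{sunflower} with kernel $T$ is a family of sets whose pairwise intersections all equal $T$.

\begin{theorem}[Füredi~\cite{Fur}]\label{thm:furedi}
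For all $m$ and $l$ there is $c>0$ such that every finite family $\cF$ of $m$-element sets has a subfamily $\cF^*$ of size at least $c|\cF|$ with the following property.
For each $F\in\cF^*$, the family $\{F\cap F' : F'\in\cF^*\setminus\{F\}\}$ is closed under intersection, and each of its members is the kernel of a sunflower of $l$ sets from $\cF^*$.
\end{theorem}

\begin{proof}[Proof of (c)$\Rightarrow$(a)]
Let $G$ have a representation with $m\ge1$ tests.
In a long ladder, color each pair $i<j$ by the outcomes of the tests on $x_iy_j$ and on $x_jy_i$.
Ramsey's theorem gives four indices, renamed $1,2,3,4$, and a test $s$ that succeeds on $x_iy_j$ and fails on $x_jy_i$ for all $i<j$, or the other way round.
In the first case $f_s(x_3)=g_s(y_4)=f_s(x_1)=g_s(y_2)$, a contradiction, and the second case is symmetric.
So ladders have bounded size.

Since $\eq$ is hereditary, it remains to find one vertex of $G$ that is a function of boundedly many others.
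We may assume that $|X|\ge|Y|$ and that no two rows are twins.
Put $F_x=\{(s,f_s(x)):s\in[m]\}$ and $F_y=\{(s,g_s(y)):s\in[m]\}$.
Adjacency is then given by a function $\varphi(F_x\cap F_y)$.
Theorem~\ref{thm:furedi} with $l=2m+2$ gives a set $X^*$ of at least $c|X|$ rows.
Call $y$ \emph{exceptional} for $x\in X^*$ if $F_x\cap F_y$ is contained in no $F_{x'}$ with $x'\in X^*\setminus\{x\}$.
A column is exceptional for at most $2^m$ rows, so some $x\in X^*$ has at most $2^m/c$ exceptional columns.

For each set $T=F_x\cap F_{x'}$ with $x'\in X^*\setminus\{x\}$, choose $2m+1$ rows other than $x$ that form a sunflower with kernel $T$.
Any $F_y$ meets at most $m$ of its petals, so a majority vote among these rows computes $\varphi(T\cap F_y)$.
Let $y,y'$ be non-exceptional columns with the same neighbors among all the chosen rows.
Take kernels $T\supseteq F_x\cap F_y$ and $T'\supseteq F_x\cap F_{y'}$.
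Then $T\cap T'$ is also a kernel, and
\begin{align*}
\varphi(F_x\cap F_y)&=\varphi(T\cap F_y)=\varphi(T\cap F_{y'})=\varphi(T\cap T'\cap F_{y'})\\
&=\varphi(T\cap T'\cap F_y)=\varphi(T'\cap F_y)=\varphi(T'\cap F_{y'})=\varphi(F_x\cap F_{y'}).
\end{align*}
Moreover, each non-exceptional neighbor of $x$ is adjacent to a chosen row, which distinguishes it from all rows.
Hence $x$ is a function of the chosen rows and the exceptional columns.
\end{proof}

\begin{proof}[Proof of (c)$\Leftrightarrow$(d)]
A matrix given by one equality test is called \emph{blocky}.
It has factorization norm at most $1$, and entrywise products of blocky matrices are blocky.
Expanding $\Phi$ as a multilinear polynomial gives $\gamma_2(G)\le4^{\eq(G)}$.
Conversely, Beke et al.~\cite[Theorem~1.1]{BGHJN} prove that a Boolean matrix of factorization norm at most $\gamma$ is a signed sum of $2^{O(\gamma^4)}$ blocky matrices.
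\end{proof}

\subsection{Reduction to Simple Neighborhoods}

The implication (b)$\Rightarrow$(c) rests on the following proposition.

\begin{proposition}\label{prop:key}
Suppose that $L(G)\le d$ and $\cov(G)\le k$, and that $\eq(G[X,N(x)])\le m$ and $\eq(G[N(y),Y])\le m$ for all rows $x$ and columns $y$.
Then $\eq(G)$ is bounded in terms of $d$, $k$ and $m$.
\end{proposition}

\begin{proof}[Proof of (b)$\Rightarrow$(c) from Proposition~\ref{prop:key}]
Suppose that $G$ has no ladder of size $h$ and $\cov(G),\cov(\overline G)\le k$.
These conditions are hereditary, and Theorem~\ref{thm:hodges} bounds $L(G)$.
We use induction on $L(X)+L(Y)$, the case of an empty side being trivial.
Call $A\subseteq X$ \emph{small} if $L(A)<L(X)$, and $B\subseteq Y$ \emph{small} if $L(B)<L(Y)$.
By induction, $G[A,Y]$ and $G[X,B]$ have bounded equality dimension for small $A$ and $B$.

Let $X_0$ and $Y_0$ consist of the vertices whose neighborhoods are small, and put $X_1=X\setminus X_0$ and $Y_1=Y\setminus Y_0$.
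By the definition of $L$, every vertex of $X_1\cup Y_1$ has a small set of non-neighbors on the other side.
Proposition~\ref{prop:key} therefore applies to $G[X_0,Y_0]$ and to the complement of $G[X_1,Y_1]$.

In $G[X_0,Y_1]$, alternately choose a column adjacent to none of the rows chosen so far, and a row adjacent to all the columns chosen so far.
After $h$ rounds we would have a ladder of size $h$, so the process stops earlier.
When it stops, $Y_1$ or $X_0$ is covered by at most $h$ small sets, and Lemma~\ref{lem:glue} bounds $\eq(G[X_0,Y_1])$.
The graph $G[X_1,Y_0]$ is symmetric.
One more use of Lemma~\ref{lem:glue} joins the four parts.
\end{proof}

We now begin the proof of Proposition~\ref{prop:key}.
Let $\kappa(G)$ be the infimum of $1/c$ over all exact systems for $G$ of margin $c>0$.
It is finite by Lemma~\ref{lem:convert}, and by Lemma~\ref{lem:round} it suffices to bound it.
Suppose for contradiction that, for fixed $d$, $k$ and $m$, there is a sequence of graphs $G$ satisfying the hypotheses with $\kappa=\kappa(G)\to\infty$.

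\emph{All objects below depend on the position in this sequence, and $O(\cdot)$, $\Omega(\cdot)$ and $o(\cdot)$ refer to it.
Estimates are uniform over all vertices and indices involved.
We pass to subsequences finitely many times without changing notation.}
In particular, a bounded nonnegative quantity may be assumed to be either $o(1)$ or $\Omega(1)$.

\subsection{Clouds}

A set $q\subseteq X$ is a \emph{virtual column} if, on every set of at most $2^{d+1}$ rows, it agrees with the neighborhood of some column.
Virtual rows are defined symmetrically.
An inequality $L\ge d+1$ is witnessed by at most $2^{d+1}$ vertices on each side.
So the bound $L(G)\le d$ survives if we add virtual columns to $G$ as new vertices, or if we add virtual rows.

Let $\cC_0$ be the family of virtual columns.
Let $\cC_{r+1}$ consist of those $q\in\cC_r$ such that, for every set $U$ of at most $d+1$ rows, some member of $\cC_r\setminus\{q\}$ agrees with $q$ on $U$.
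Define families $\mathcal R_r$ of virtual rows symmetrically.

\begin{lemma}\label{lem:rank}
The families $\cC_{d+1}$ and $\mathcal R_{d+1}$ are empty.
\end{lemma}
\begin{proof}
We show by induction on $r$ that if $q\in\cC_r$ and $|U|\le d+1-r$, then the set of columns that agree with $q$ on $U$ has Littlestone dimension at least $r$.
For $r=0$ this set is nonempty.
For $r\ge1$, take $q'\in\cC_{r-1}$ that agrees with $q$ on $U$ and differs from it at some row $x$.
Apply the induction hypothesis to both $q$ and $q'$ with the set $U\cup\{x\}$, and split by $x$.
Taking $r=d+1$ and $U=\emptyset$ now proves the lemma.
\end{proof}

A \emph{cloud} is a probability distribution $\mu$ on one side of $G$.
Its \emph{center} $\cen(\mu)$ is the set of vertices $v$ on the other side with $\mu(N(v))>1/2$.
A family of clouds is \emph{sharp} if
\[
\min\{\mu(N(v)),\,1-\mu(N(v))\}=o(1)
\]
for all its clouds $\mu$ and all vertices $v$.
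By the union bound, the centers in a sharp family are eventually virtual rows or columns.

\begin{lemma}\label{lem:sharpen}
Let $\mathbf u$ be a random index into a sharp family $(\mu_u)$ of clouds on one side, and let $\mathbf t$ be another random variable.
There is an event of probability $\Omega(1)$, determined by $(\mathbf t,\mathbf u)$, conditioned on which the mixtures $\E[\mu_{\mathbf u}\mid \mathbf t=t]$ form a sharp family.
\end{lemma}
\begin{proof}
Suppose that, for each $t$, the centers that occur together with $\mathbf t=t$ have Littlestone dimension at most $\rho$, when regarded as new vertices.
Initially $\rho=d$.
Let
\[
\gamma(t)=\max_v\min\bigl\{\Pr[v\in\cen(\mu_{\mathbf u})\mid \mathbf t=t],\ \Pr[v\notin\cen(\mu_{\mathbf u})\mid \mathbf t=t]\bigr\}
\]
and $\bar\gamma=\E\gamma(\mathbf t)$.
If $\bar\gamma=o(1)$, discard the values $t$ with $\gamma(t)>\sqrt{\bar\gamma}$, and we are done.
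If $\bar\gamma=\Omega(1)$, split the centers for each $t$ by a maximizing vertex $v$, and keep a part of Littlestone dimension less than $\rho$.
This keeps probability at least $\bar\gamma$ and lowers $\rho$.
For $\rho=0$ we have $\bar\gamma=0$, so the process ends within $d$ such steps.
\end{proof}

\subsection{Configurations}

Let $(\mu_i)_{i\in I}$ and $(\nu_j)_{j\in J}$ be finite sharp families of clouds on $X$ and on $Y$.
Draw $(\ri,\rj)$ from a distribution on $I\times J$, and then draw $\rx$ from $\mu_{\ri}$ and $\ry$ from $\nu_{\rj}$ independently.
Indices of probability zero are always deleted.
Let $\cE$ be an event, possibly depending on further randomness, that has probability $1-o(1)$ and implies $\rx\sim\ry$.

Let $G^*$ be the graph with sides $I\times X$ and $J\times Y$ in which $(i,x)\sim(j,y)$ if and only if $x\sim y$.
The \emph{value} of a system $(a,b)$ for $G^*$ is
\[
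\E\bigl[\mathbf 1_{\cE}\ip{a_{\ri,\rx}}{b_{\rj,\ry}}\bigr].
\]
The system is \emph{row-local} if, for each coordinate $e$, the rows of $G$ that appear in $A_e$ lie in the neighborhood of one column.
\emph{Column-local} systems are defined symmetrically.
An exact system is local in both senses.
Conversely, by the hypothesis on neighborhoods and Lemma~\ref{lem:convert}, a system that is local in either sense yields an exact system with at least $8^{-m}$ times its value.
So the following three conditions are equivalent:
\begin{equation}\label{eq:critical}
\text{all exact / all row-local / all column-local systems have value }O(1/\kappa).
\end{equation}
When they hold, we call these data a \emph{configuration}.
It has \emph{level} $(r,r')$ if all $\cen(\mu_i)$ lie in $\mathcal R_r$ and all $\cen(\nu_j)$ lie in $\cC_{r'}$.

Configurations of level $(0,0)$ exist.
Indeed, the vectors $(\ip{a_x}{b_y})_{xy\in E(G)}$ of exact systems for $G$ form a bounded convex set, as we see by taking weighted direct sums.
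Each of them has an entry at most $1/\kappa$.
The minimax theorem gives a distribution on edges under which every exact system has expected inner product at most $1/\kappa$.
Take $I=X$ and $J=Y$, with clouds concentrated on single vertices.

By Lemma~\ref{lem:rank}, there is a level $(r,r')$ with $r+r'$ \emph{maximal} among the levels of configurations along all subsequences.
We fix this level and pass to the corresponding subsequence.

Two operations produce new configurations.
We describe them for columns, and the versions for rows are symmetric.

\paragraph*{Restriction}
We may condition on an event of probability $\Omega(1)$ that is determined by $(\ri,\rj)$.
We may also condition on an event $\{\rj\in J_0,\ \ry\in T_{\rj}\}$ of probability $\Omega(1)$, provided that $\nu_j(T_j)=\Omega(1)$ for $j\in J_0$.
In the second case each $\nu_j$ is conditioned on $T_j$, so the clouds stay sharp and keep their centers.
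In both cases all probabilities and values are multiplied by at most $O(1)$.
The result is a configuration of the same level.

\paragraph*{Merging}
Let $\pi\colon J\to J'$ be a map and let $(\nu'_g)_{g\in J'}$ be a sharp family of clouds on $Y$.
Draw $\ry'$ from $\nu'_{\pi(\rj)}$ using fresh randomness.
If $\Pr[\rx\sim\ry']=1-o(1)$, then $(\ri,\pi(\rj),\rx,\ry')$ with the event $\cE\cap\{\rx\sim\ry'\}$ is a configuration.
To check~\eqref{eq:critical}, take a row-local system $(a,b')$ for the new data and put
\[
b_{j,y}=\E\bigl[b'_{\pi(j),\ry'}\mid\rj=j\bigr].
\]
Then $(a,b)$ is a row-local system for the old data, and its value is at least that of $(a,b')$.

\subsection{Removing Helpers}

For $j\in J$, let $Y_{-j}$ be the union of the supports of the clouds $\nu_{j'}$ with $j'\ne j$.
A configuration is \emph{column-private} if
\begin{equation}\label{eq:private}
\sum_{j\in J}\ \max_{v\in Y_{-j}}\Pr\bigl[\rj=j,\ v\in\cen(\mu_{\ri})\bigr]=o(1),
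\end{equation}
where an empty maximum is $0$.
\emph{Row-private} configurations are defined symmetrically.

\begin{lemma}\label{lem:private}
A configuration of the maximal level $(r,r')$ can be made column-private by restrictions and by one merging of columns with $\cen(\nu'_{\pi(j)})=\cen(\nu_j)$ for all $j$.
\end{lemma}
\begin{proof}
\emph{Step 1: preparation.}
Merge the indices $j$ that have the same center, keeping one of their clouds.
This is allowed, because it changes each $\nu_j(N(x))$ by $o(1)$.
The centers $\cen(\nu_j)$ are now distinct.

Let $P_j$ be the law of $\rx$ given $\rj=j$.
By Lemma~\ref{lem:sharpen} with $(\mathbf t,\mathbf u)=(\rj,\ri)$, we may restrict so that the clouds $P_j$ form a sharp family.
Put $p_j=\cen(P_j)\subseteq Y$; these are the helpers of $j$.
All later restrictions in this proof concern only $\rj$ and $\ry$, so they do not change any $P_j$.

\medskip\noindent
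\emph{Step 2: the helper relation is defined by equalities.}
Fix an exact system $(a,b)$ for $G$ of margin $1/(2\kappa)$.
Put $z_j=\E[\mathbf 1_{\cE}\,a_{\rx}\mid\rj=j]$ and $\hat z_j=z_j/\|z_j\|$, with $\hat z_j=0$ if $z_j=0$.
Assigning $a_x$ to $(i,x)$ and $\hat z_j$ to $(j,y)$ gives a row-local system of value $\E\|z_{\rj}\|$.
By~\eqref{eq:critical}, this value is at most $C/\kappa$ for a constant $C$.
Markov's inequality lets us restrict to the indices $j$ with
\[
\|z_j\|\le 2C/\kappa\qquad\text{and}\qquad\Pr[\cE\mid\rj=j]\ge3/4 .
\]
For $v\in p_j$ we then have $\Pr[\cE,\ \rx\sim v\mid\rj=j]\ge3/4-o(1)\ge1/2$.
Hence $\ip{z_j}{b_v}\ge1/(4\kappa)$, and so
\begin{equation}\label{eq:helper}
\ip{\hat z_j}{b_v}\ge\frac1{8C}\qquad\text{for all }v\in p_j .
\end{equation}

Let $H$ be the bipartite graph with sides $J$ and $Y$ in which $j$ has neighborhood $p_j$.
Its rows are virtual rows of $G$, so $L(H)\le d$.
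Fix $t$ with $\delta_d(t)<1/4$.
By Theorem~\ref{thm:vc} and sharpness, each $p_j$ is the majority vote of $t$ rows of $G$.
Consequently,
\[
\eq(H[J,B])\le tm\qquad\text{whenever }B\subseteq N_G(x)\text{ for some row }x.
\]
This applies to every set $B_e$ of the system $(a,b)$.
So~\eqref{eq:helper} and Lemma~\ref{lem:convert} give an exact system for $H$ of margin $\Omega(1)$.
Each $p_j$ is covered by $t$ neighborhoods of rows of $G$, so $\eq(H[J,p_j])=O(1)$ by Lemma~\ref{lem:glue}.
Lemma~\ref{lem:round} now yields $\eq(H)=O(1)$.
We may assume that there are a fixed $m_1$ and a fixed $\Phi$ with
\[
v\in p_j\iff\Phi\bigl(\{s\in[m_1] : f_s(j)=g_s(v)\}\bigr)=1 .
\]

\medskip\noindent
\emph{Step 3: aligning the tests.}
Treat $s=1,\dots,m_1$ in turn.
If $\Pr[f_s(\rj)=g_s(\ry)]\ge1/2$, restrict to this event and call $s$ \emph{diagonal}.
Otherwise, color all labels red or blue at random.
For some coloring, the event that $f_s(\rj)$ is red and $g_s(\ry)$ is blue has probability at least $1/8$, and we restrict to it.
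In both cases we also discard the indices $j$ for which the event has conditional probability less than $1/16$, so that the restriction is legitimate.

Let $\Delta$ be the set of diagonal tests, which we may assume to be fixed.
Put $S(j,j')=\{s\in\Delta : f_s(j)=f_s(j')\}$.
For all remaining indices $j,j'$ and all $v$ in the support of $\nu_{j'}$, we now have
\begin{equation}\label{eq:aligned}
v\in p_j\iff\Phi(S(j,j'))=1 .
\end{equation}

\medskip\noindent
\emph{Step 4: making the groups regular.}
Put $f_0(j)=j$.
For $S\subseteq\Delta$, an \emph{$S$-group} is a class of the partition of $J$ by the values of $(f_s)_{s\in S}$.
For $s\in(\Delta\cup\{0\})\setminus S$, let
\[
Q(S,s)=\sum_{S\text{-groups }\Gamma}\ \max_z\ \Pr[\rj\in\Gamma,\ f_s(\rj)=z].
\]
Treat the pairs $(S,s)$ in turn.
If $Q(S,s)=\Omega(1)$, restrict each $S$-group to its most likely value of $f_s$.
After this, for every pair $(S,s)$, either $f_s$ is constant on each $S$-group or $Q(S,s)=o(1)$.
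Both properties survive further restrictions of $\rj$.

Suppose that $\Phi(S(j,j'))=0$ for all distinct $j,j'$.
By~\eqref{eq:aligned}, every $v\in Y_{-j}$ lies outside $p_j$.
Thus
\[
\Pr[v\in\cen(\mu_{\ri})\mid\rj=j]\le2P_j(N(v))=o(1),
\]
and the configuration is column-private.

\medskip\noindent
\emph{Step 5: the other case raises the level.}
Otherwise, along a subsequence, there is a fixed set $S$ with $\Phi(S)=1$ such that $S=S(j,j')$ for some distinct $j,j'$.
For each $s\in(\Delta\cup\{0\})\setminus S$, the map $f_s$ is not constant on the $S$-group of this pair, so $Q(S,s)=o(1)$.

Let $\pi(j)$ be the $S$-group of $j$.
By Lemma~\ref{lem:sharpen} with $(\mathbf t,\mathbf u)=(\pi(\rj),\rj)$, we may restrict so that the clouds $\nu'_\Gamma=\E[\nu_{\rj}\mid\rj\in\Gamma]$ form a sharp family.
Next, discard the groups in which some index has conditional probability greater than $\sqrt{Q(S,0)}$.
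Their total probability is at most $\sqrt{Q(S,0)}=o(1)$.

To sample $\ry'$ from $\nu'_{\pi(\rj)}$, draw a fresh index $\rj'$ from the conditional law on the group of $\rj$, and then draw $\ry'$ from $\nu_{\rj'}$.
For $s\in\Delta\setminus S$ we have $\Pr[f_s(\rj)=f_s(\rj')]\le Q(S,s)=o(1)$.
So $S(\rj,\rj')=S$ with probability $1-o(1)$, and then $\ry'\in p_{\rj}$ by~\eqref{eq:aligned}.
Given $\rj$ and $\ry'$, the row $\rx$ has law $P_{\rj}$.
Hence $\Pr[\rx\sim\ry']=1-o(1)$, and merging produces a configuration.

Consider one of its centers $q=\cen(\nu'_\Gamma)$ and a set $U$ of at most $d+1$ rows.
By sharpness and Markov's inequality, $\cen(\nu_j)$ agrees with $q$ on $U$ for all but an $o(1)$ share of the indices $j\in\Gamma$.
These centers are distinct and each has share $o(1)$, so one of them agrees with $q$ on $U$ and differs from $q$.
It lies in $\cC_{r'}$, and hence in $\cC_l$ for every $l\le r'$.
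Starting from $q\in\cC_0$, we conclude successively that $q\in\cC_1,\dots,q\in\cC_{r'+1}$.
The new configuration has level $(r,r'+1)$, which contradicts maximality.
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Apply Lemma~\ref{lem:private} to the columns and then to the rows.
The second application preserves~\eqref{eq:private}: it keeps the centers $\cen(\mu_{\ri})$, does not enlarge the supports of the clouds $\nu_j$, and multiplies probabilities by at most $O(1)$.
So there is a configuration that is both column-private and row-private.
Write $W(i,j)=\Pr[\ri=i,\rj=j]$, and let $P_j$ again denote the law of $\rx$ given $\rj=j$.

We first show that single pairs carry little weight:
\begin{equation}\label{eq:atoms}
\sum_j\max_iW(i,j)=o(1).
\end{equation}
Let $i(j)$ be a maximizing index.
Since $\rx\sim\ry$ with probability $1-o(1)$, the center of $\mu_{\ri}$ is empty with probability $o(1)$.
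For every nonempty center, choose $v_i\in\cen(\mu_i)$.
Consider the system with one coordinate for each $i\in I$, in which $(i,x)$ receives the $i$-th unit vector if $v_i$ exists and $x\sim v_i$, all other rows receive $0$, and $(j,y)$ receives the $i(j)$-th unit vector.
It is row-local and has value at least $\Pr[\ri=i(\rj)]-o(1)$.
So~\eqref{eq:critical} implies~\eqref{eq:atoms}.

Now draw one representative $x_i$ from each $\mu_i$ and one representative $y_j$ from each $\nu_j$, all independently.
Let $G'$ be the bipartite graph with sides $I$ and $J$ in which $i\sim j$ if and only if $x_i\sim y_j$.
Every induced subgraph of $G'$ either contains twins or is isomorphic to an induced subgraph of $G$.
Hence $\cov(G')\le k$.
Give the edge $ij$ weight $W(i,j)$.
The expected total weight of the edges is $\Pr[\rx\sim\ry]=1-o(1)$.

Put
\[
\varepsilon_j=\max_{v\in Y_{-j}}\ \sum_{i:\,x_i\sim v}W(i,j).
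\]
We claim that $\E\sum_j\varepsilon_j=o(1)$.
Fix $t$ and $j$, and let $\beta_j=\Pr[\rj=j]$.
Draw $i_1,\dots,i_t$ independently from the distribution $W(\cdot,j)/\beta_j$.
By convexity of the maximum,
\[
\E\,\varepsilon_j\le\beta_j\,\E\max_{v\in Y_{-j}}\tfrac1t\,|\{l : x_{i_l}\sim v\}| .
\]
The indices $i_l$ are distinct except with probability at most $t^2\max_iW(i,j)/\beta_j$.
Outside this event, the rows $x_{i_l}$ can be coupled to coincide with $t$ independent samples from $P_j$.
Theorem~\ref{thm:vc} therefore gives
\[
\E\,\varepsilon_j\le\beta_j\max_{v\in Y_{-j}}P_j(N(v))+\beta_j\delta_d(t)+t^2\max_iW(i,j).
\]
Sum this over $j$.
The first terms add up to $o(1)$ by~\eqref{eq:private} and sharpness of the clouds $\mu_i$.
The last terms add up to $o(1)$ by~\eqref{eq:atoms}.
Since $t$ is arbitrary, the claim follows.

Finally, repeatedly delete a $k$-covered vertex of $G'$ until nothing is left.
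When a column $j$ is deleted, its remaining edges have weight at most $k\bigl(\varepsilon_j+\max_iW(i,j)\bigr)$.
So the edges deleted together with columns have expected total weight $o(1)$.
By symmetry, so do the edges deleted together with rows.
But every edge is deleted, and their expected total weight is $1-o(1)$.
This contradiction proves Proposition~\ref{prop:key}, and with it Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:labels}]
By Theorem~\ref{thm:main}, each graph in the class has a representation with $m=O(1)$ tests.
We may rename the labels of each test so that they lie in $[n]$.
A vertex stores its side, the function $\Phi$, and its $m$ labels, which takes $m\lceil\log_2n\rceil+O(1)$ bits.
Replacing each label by its value under a common random hash function with range $[3m]$ gives a sketch of constant size.
The necessity of stability is proved in~\cite{HWZ}.
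\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:general}]
The first claim is Theorem~\ref{thm:main} applied to the doubles.
For the second, any two color classes induce a stable bipartite graph of bounded functionality, and hence of bounded equality dimension.
These boundedly many rectangles cover the edges of the double, so Lemma~\ref{lem:glue} applies.
\end{proof}

\section{Open Questions}

In a non-bipartite graph, a helper of a column may itself be one of the rows.
Our induction does not control such helpers.

\begin{question}
Is every stable class of graphs of bounded functionality set-defined?
\end{question}

A bipartite graph without $4$-cycles and with minimum degree greater than $2k$ has no $k$-covered vertex.
These may be the only obstructions needed in condition~(b).

\begin{question}
Suppose that a stable class of bipartite graphs has unbounded equality dimension.
Must its graphs, or their bipartite complements, contain induced subgraphs without $4$-cycles and of arbitrarily large minimum degree?
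\end{question}

Our last question is quantitative.

\begin{question}
How large can $\eq(G)$ be for a bipartite graph $G$ with $\fun(G)\le k$ and no ladder of size $h$?
\end{question}

\end{document}
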